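# Basic double links and the arithmetical rank of Stanley–Reisner ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the arithmetical rank of the Stanley–Reisner ideal of a vertex decomposable complex equals its projective dimension, over every field. Over infinite fields the same holds for every shellable complex Δ with at least 2 dim Δ + 5 vertices. In particular, every connected graph defines a set-theoretic complete intersection. This answers in all characteristics a question of Morales about polygons. Barile asked whether every complex that is Cohen–Macaulay over all fields defines a set-theoretic complete intersection. We show that the answer is yes in dimension one and no in general, even for Gorenstein complexes. The main tool is a set-theoretic form of the basic double link that Nagel and Römer attach to a vertex.

## 1. Introduction

Let $K$ be a field, $E$ a set with $n$ elements, and $S=K[x_v: v\in E]$. The *arithmetical rank* $\operatorname{ara} I$ of an ideal $I\subset S$ is the least number of polynomials that generate $I$ up to radical. As usual, they need not be homogeneous. If $\operatorname{ara} I=\operatorname{ht} I$, then $I$ is a *set-theoretic complete intersection*.

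Let $\Delta$ be a simplicial complex on $E$, with Stanley–Reisner ideal $I_\Delta$. We assume $\emptyset\in\Delta$, but elements of $E$ need not be vertices. Let $d(\Delta)$ be the smallest cardinality of a facet. Then

$$n-d(\Delta)\ \le\ \operatorname{pd} S/I_\Delta\ \le\ \operatorname{ara} I_\Delta. \tag{1}$$

The first term is the largest height of a minimal prime, and the second inequality is due to Lyubeznik [Ly]. The basic problem of the subject is to decide when $\operatorname{ara}=\operatorname{pd}$.

Barile [B1, B2] raised the question whether $I_\Delta$ is a set-theoretic complete intersection whenever $\Delta$ is Cohen–Macaulay over every field. She noted that this is open even for Gorenstein complexes and for one-dimensional complexes. She attributes the case of polygons to Morales.

### Previous results

The main classes for which $\operatorname{ara}=\operatorname{pd}$ was known are:

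- ideals with a 2-linear resolution (Morales [Mo]; Barile and Terai [BT1], who also show that the equality survives attaching a cone over a single face);
- Cohen–Macaulay ideals of height two (Kimura [Ki]) and Gorenstein ideals of height three (Kimura and Terai [KT2]);
- ideals with at most five generators or at most four minimal primes (Kimura, Rinaldo and Terai [KRT]);
- matroid complexes, after localizing at the origin (Varbaro [Va]);
- special edge ideals, including those of forests [KT1], of certain unmixed bipartite graphs [Ku], of clique-whiskered graphs [Ma], and of Cohen–Macaulay chordal graphs [BM];
- polygons with at most six vertices [B1, B2], and all polygons in positive characteristic (Barile and Terai [BT2]).

Equality fails for the six-vertex projective plane when $\operatorname{char}K\ne2$ (Yan [Ya]). That complex is not Cohen–Macaulay in characteristic 2, so it does not answer Barile's question.

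### New results

Following [PB, BW], $\Delta$ is *vertex decomposable* if it is a simplex, or if it has a vertex $v$ such that the link $\operatorname{lk}v$ and the deletion $\operatorname{del}v$ are vertex decomposable and every facet of $\operatorname{del}v$ is a facet of $\Delta$.

**Theorem A.** *Let $K$ be any field, and let $\Delta$ be vertex decomposable, pure or not. Then*
$$\operatorname{ara} I_\Delta=\operatorname{pd} S/I_\Delta=n-d(\Delta).$$
*In particular, if $\Delta$ is pure, then $I_\Delta$ is a set-theoretic complete intersection.*

**Theorem B.** *Let $K$ be infinite, and let $\Delta$ be shellable, pure or not, with $n\ge 2\dim\Delta+5$. Then the conclusions of Theorem A hold.*

Theorem B covers all but finitely many shellable complexes of each dimension. The following consequences of Theorem A and its proof hold over every field.

**Corollary 1.1.**

1. *If $\operatorname{depth}S/I_\Delta\le2$, then $\operatorname{ara} I_\Delta=\operatorname{pd} S/I_\Delta$. In particular, every connected one-dimensional complex, and so every polygon, defines a set-theoretic complete intersection.*
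2. *The equality $\operatorname{ara}=\operatorname{pd}$ holds for the edge ideals of all chordal graphs and all sequentially Cohen–Macaulay bipartite graphs. In particular, the edge ideal of a bipartite graph is a set-theoretic complete intersection if and only if it is Cohen–Macaulay.*
3. *All triangulated 2-spheres, and the barycentric subdivisions of all pure shellable complexes, define set-theoretic complete intersections.*

The combinatorial hypotheses cannot be replaced by homological ones. This is a short application of Grothendieck's purity theorem.

**Theorem C.** *Let $\Delta$ be a triangulation of the Poincaré homology sphere, or the 2-skeleton of one. Then $\Delta$ is Cohen–Macaulay over every field, and in the first case it is Gorenstein over every field. But $I_\Delta$ is not a set-theoretic complete intersection over any field.*

Thus Barile's question has a negative answer, and the bound on the depth in Corollary 1.1(1) is sharp.

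### The method

Nagel and Römer [NR] observed that the decomposition
$$I_\Delta=x_v\,I_{\operatorname{lk}v}+I_{\operatorname{del}v}$$
is a basic double link when $\Delta$ is pure and the deletion is Cohen–Macaulay of the same dimension. Geometrically, the link is a divisor on a carrier given by the deletion, and one adds to it a hyperplane section of that carrier. They iterate this to control the liaison class of $I_\Delta$. We iterate it to control the number of equations.

The difficulty is that the link is rarely cut out on the deletion by one equation. It is, however, cut out by one equation on another carrier $Z$, obtained by dropping one of its own defining equations. We degenerate $Z$ into the deletion while keeping the link fixed, and we use $x_v$ itself as the parameter of the degeneration. Lemma 2.1 shows that this suffices.

**Notation.** For $F\subseteq E$, put $x_F=\prod_{v\in F}x_v$, and let $L_F\subseteq\mathbb A^E$ be the coordinate subspace spanned by the basis vectors $\varepsilon_v$, $v\in F$. Put
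$$X_\Delta=V(I_\Delta)=\bigcup_{F\in\Delta}L_F.$$
Closed sets are defined over $K$, and their points are taken in an algebraic closure unless stated otherwise.

## 2. Set-theoretic basic double links

The next lemma uses the idempotent argument of Mohan Kumar [MK]. Equations of a similar shape, for linear carriers, appear in [B1, BT1, Ki].

**Lemma 2.1.** *Let $R$ be a Noetherian ring, $\mathfrak a\subseteq R$ an ideal, and $s,q_1,\dots,q_r\in R$. Assume:*

- *(a) $V(\mathfrak a+(s))\subseteq V(q_1,\dots,q_r)$;*
- *(b) the localization $(\mathfrak a/\mathfrak a^2)_s$ is generated by $r$ elements.*

*Then for every $f\in R$, the set $V(s,q_1,\dots,q_r)\cup V(\mathfrak a+(f))$ is defined by $r+1$ equations.*

*Proof.* By (a), a power of each $q_i$ is congruent modulo $s$ to some $a_i\in\mathfrak a$. Choose $y_1,\dots,y_r\in\mathfrak a$ generating $(\mathfrak a/\mathfrak a^2)_s$, and put
$$g_i=a_i^2+sy_i,\qquad \mathfrak c=(g_1,\dots,g_r)\subseteq\mathfrak a.$$
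Then $V(\mathfrak c+(s))=V(s,q_1,\dots,q_r)$ and $\mathfrak a_s=\mathfrak c_s+\mathfrak a_s^2$.

In $B=(R/\mathfrak c)_s$, the finitely generated ideal $\mathfrak aB$ therefore equals its square. So it is generated by an idempotent $e$, and $(\mathfrak a+(f))B$ is generated by $e+(1-e)f$. Clearing denominators, choose $u\in R$ whose image generates $(\mathfrak a+(f))B$.

Consider $V(g_1,\dots,g_r,su)$. Its part where $s=0$ is $V(s,q_1,\dots,q_r)$. Its part where $s\neq0$ is $V(\mathfrak a+(f))\setminus V(s)$. By (a), the union of these two parts is the required set. ∎

The set in the lemma is the zero set of $sJ+\mathfrak c$, where $J=\mathfrak a+(f)$. This is the form of a basic double link.

We also need a standard general position statement. A set of negative dimension is empty.

**Lemma 2.2.** *Let $Y\subseteq\mathbb A^E$ be closed, and let $f_1,\dots,f_k,g\in S$. There are $c_i\in S$ such that*
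$$\dim\Big(\big(Y\cap V(f_1+c_1g,\dots,f_k+c_kg)\big)\setminus V(g)\Big)\le\dim Y-k.$$

*Proof.* Consider the minimal primes of $Y$ that do not contain $g$. By prime avoidance, choose $c_1$ lying in exactly those among them that do not contain $f_1$. Then $f_1+c_1g$ lies in none of them. Replace $Y$ by the closure of $(Y\cap V(f_1+c_1g))\setminus V(g)$ and repeat. ∎

## 3. Degenerations

A *family* $\varphi$ is an automorphism of $\mathbb A^E$ over $K[t,t^{-1}]$. We write $\varphi_t$ for its value at $t\ne0$. For a closed set $Z$, let $I(\varphi,Z)\subseteq S[t]$ be the ideal of polynomials vanishing on
$$\{(\varphi_t(z),t): z\in Z,\ t\neq0\}.$$
Let $\lim_\varphi Z$ be the fibre at $t=0$ of the closure of this set. It is the zero set of the ideal $\{H(x,0):H\in I(\varphi,Z)\}$.

The operation $\lim_\varphi$ preserves inclusions and finite unions. If $\varphi_t(Z)=Z$ for all $t$, then $\lim_\varphi Z=Z$.

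Two successive degenerations can be combined into one.

**Lemma 3.1.** *Let $\varphi,\psi$ be families and $Z$ a closed set. For $N\gg0$, the family $\chi_t=\psi_t\circ\varphi_{t^N}$ satisfies*
$$\lim\nolimits_\chi Z\subseteq\lim\nolimits_\psi(\lim\nolimits_\varphi Z).$$

*Proof.* Put $Y=\lim_\varphi Z$ and take $Q\in I(\psi,Y)$. Write
$$Q(\psi_t(x),t)=\sum_{j\in\mathbb Z} t^jG_j(x),$$
a finite sum. Every $G_j$ vanishes on $Y$. By the Nullstellensatz, after replacing $Q$ by a power we may assume $G_j=H_j(x,0)$ with $H_j\in I(\varphi,Z)$.

Write $H_j=G_j+\sum_{i\ge1}t^iH_{ji}(x)$. Then
$$\sum_j t^jH_j(\psi_t^{-1}(x),t^N)=Q(x,t)+\sum_j\sum_{i\ge1}t^{j+Ni}H_{ji}(\psi_t^{-1}(x)).$$
The left side vanishes at $(\chi_t(z),t)$ for $z\in Z$. For large $N$, the double sum lies in $tS[t]$. Hence $Q(x,0)$ vanishes on $\lim_\chi Z$. Apply this to finitely many generators of $I(\psi,Y)$. ∎

We use two kinds of families. A *scaling* has the form $x_v\mapsto t^{-w_v}x_v$ with $w\in\mathbb Z^E$. The next lemma is the usual Gröbner degeneration.

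**Lemma 3.2.** *If $\dim Z\le d\le n$, there is a scaling $\varphi$ with $\lim_\varphi Z\subseteq\bigcup_{|F|=d}L_F$.*

*Proof.* For each $G\subseteq E$ with $|G|=d+1$, some nonzero polynomial $P_G$ in the variables indexed by $G$ vanishes on $Z$. Choose $w$ giving distinct weights to the monomials of each $P_G$. Divide $P_G((t^{w_v}x_v)_v)$ by its lowest power of $t$ and set $t=0$. This shows that a monomial supported in $G$ vanishes on the limit. So no point of the limit has $d+1$ nonzero coordinates. ∎

For $\emptyset\ne\rho\subseteq E$ and $w\in E\setminus\rho$, the *shear* $(\rho,w)$ is the family
$$x_w\mapsto x_w+t^{-1}x_\rho,$$
with all other coordinates fixed. Define the *successors* of a set $F\subseteq E$ under this shear as follows.

- If $\rho\not\subseteq F$ or $w\in F$, the only successor is $F$.
- Otherwise, the successors are the sets $(F\cup\{w\})\setminus\{r\}$ with $r\in\rho$.

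In the first case the shear preserves $L_F$. In the second it maps $L_F$ onto the hypersurface $tx_w=x_\rho$ in $L_{F\cup\{w\}}$. In both cases,

$$\lim L_F\subseteq\bigcup_{F'\text{ a successor of }F}L_{F'}. \tag{2}$$

For $|\rho|=1$ this is the familiar degeneration behind combinatorial shifting.

## 4. Vertex decomposable complexes

We work with slightly larger classes. Define $\mathcal D_d$, for $d\ge0$, recursively:

- **(D0)** Every complex belongs to $\mathcal D_0$.
- **(D1)** A simplex with at least $d$ vertices belongs to $\mathcal D_d$.
- **(D2)** If $d\ge1$ and $v$ is a vertex of $\Delta$ with $\operatorname{del}v\in\mathcal D_d$ and $\operatorname{lk}v\in\mathcal D_{d-1}$, then $\Delta\in\mathcal D_d$.

In (D2), the link and the deletion have ground set $E\setminus\{v\}$. Every complex in $\mathcal D_d$ has a face of size $d$. By induction on the definition, a vertex decomposable complex $\Delta$ lies in $\mathcal D_d$ for all $d\le d(\Delta)$.

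**Proposition 4.1.** *Let $\Gamma\in\mathcal D_d$, and let $Z$ be closed with $\dim Z\le d$. There is a family $\varphi$ such that $\lim_\varphi Z\subseteq X_\Gamma$ and $\varphi_t(L_G)=L_G$ for all $G\in\Gamma$ and all $t\ne0$.*

*Proof.* Call a shear $(\rho,w)$ *allowed* if $\rho\notin\Gamma$. Scalings and allowed shears preserve each $L_G$ with $G\in\Gamma$. By Lemmas 3.1 and 3.2 and by (2), it suffices to prove the following claim.

*There is a finite sequence of allowed shears after which all iterated successors of every $d$-subset of $E$ are faces of $\Gamma$.*

We follow the definition of $\mathcal D_d$. Case (D0) is trivial.

In case (D1), let $\Gamma$ be the simplex on $G$. Apply the shears $(\{u\},w)$ for all $u\notin G$ and $w\in G$, in any order. During this process a set can only lose elements outside $G$ and gain elements of $G$. Suppose a final set $F$ contains some $u\notin G$. Since $|F|=d\le|G|$, it misses some $w\in G$. Then it also contained $u$ and missed $w$ when $(\{u\},w)$ was applied. So $u$ was removed at that step, a contradiction.

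In case (D2), take a sequence that works for $\operatorname{lk}v$ and $d-1$. Replace each of its shears $(\rho,w)$ by $(\rho\cup\{v\},w)$. The new shears are allowed for $\Gamma$, and they do not change sets that avoid $v$. A successor of $F'\cup\{v\}$ either avoids $v$, or has the form $F''\cup\{v\}$ with $F''$ a successor of $F'$ under $(\rho,w)$. So after this sequence, every resulting set that contains $v$ is a face of $\Gamma$.

Now apply a sequence that works for $\operatorname{del}v$ and $d$. Its shears are allowed for $\Gamma$, so they do not change faces of $\Gamma$. They move all $d$-sets avoiding $v$ into $\operatorname{del}v$. This proves the claim. ∎

**Theorem 4.2.** *If $\Delta\in\mathcal D_d$, then $\operatorname{ara} I_\Delta\le n-d$.*

*Proof.* In case (D0), use the classical equations
$$q_j=\sum_{F\notin\Delta,\ |F|=j}x_F\qquad(1\le j\le n).$$
They vanish on $X_\Delta$. At a point with support $G\notin\Delta$, we have $q_{|G|}=x_G\ne0$. Case (D1) is clear.

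In case (D2), put $h=n-d$, $E'=E\setminus\{v\}$, $\Gamma=\operatorname{del}v$ and $\Lambda=\operatorname{lk}v$. By induction there are polynomials on $\mathbb A^{E'}$ with
$$X_\Gamma=V(q_1,\dots,q_{h-1}),\qquad X_\Lambda=V(f_1,\dots,f_h).$$
By Lemma 2.2, after adding multiples of $f_h$ to the other $f_i$, we have
$$Z:=V(f_1,\dots,f_{h-1})=X_\Lambda\cup Z',$$
where $Z'$ is closed and $\dim Z'\le(n-1)-(h-1)=d$.

Apply Proposition 4.1 to $\Gamma$ and $Z'$. Since $\Lambda\subseteq\Gamma$, the resulting family satisfies
$$\varphi_t(X_\Lambda)=X_\Lambda,\qquad \lim\nolimits_\varphi Z\subseteq X_\Gamma.$$

Now identify the parameter $t$ with the variable $x_v$. Put
$$\tilde f_i=f_i\circ\varphi_t^{-1}\in S[t^{-1}],\qquad \mathfrak a=(\tilde f_1,\dots,\tilde f_{h-1})S[t^{-1}]\cap S.$$
Let $f=t^N\tilde f_h$, with $N$ large enough that $f\in S$.

The set $V(\mathfrak a)$ is the closure of $\{(\varphi_t(z),t):z\in Z,\ t\ne0\}$. Therefore $V(\mathfrak a+(t))\subseteq X_\Gamma\times\{0\}$. Also, $\mathfrak a_t$ is generated by $h-1$ elements. Lemma 2.1, with $s=t$ and $r=h-1$, shows that
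$$(X_\Gamma\times\{0\})\cup V(\mathfrak a+(f))$$
is defined by $h$ equations. The fibre of this set at $t=0$ is $X_\Gamma$. Its fibre at each $t\ne0$ is $\varphi_t(X_\Lambda)=X_\Lambda$. So the set is $X_\Delta$. ∎

**Proof of Theorem A.** Apply Theorem 4.2 with $d=d(\Delta)$, and use (1). ∎

**Proof of Corollary 1.1.** (1) Every complex with a vertex lies in $\mathcal D_1$: delete vertices until one is left.

Every connected complex with at least two vertices lies in $\mathcal D_2$. If it has exactly two vertices, it is a simplex. Otherwise, delete a leaf of a spanning tree. The deletion is connected and the link has a vertex, so (D2) applies by induction.

Depth one implies that $\Delta$ has a vertex. Depth two implies that it is connected and has at least two vertices. So if the depth is $d\le2$, then $\Delta\in\mathcal D_d$. Now use Theorem 4.2, the Auslander–Buchsbaum formula and (1).

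(2) The independence complexes of these graphs are vertex decomposable, by [Wo] and [VT] respectively. A monomial set-theoretic complete intersection is Cohen–Macaulay by (1).

(3) These complexes are vertex decomposable by [PB]. ∎

## 5. Shellable complexes

In this section $K$ is infinite. We add one facet at a time. There is no longer a variable available to serve as $s$ in Lemma 2.1, but in large codimension we can construct a suitable $s$.

**Proposition 5.1.** *Let $X\subseteq\mathbb A^E$ be defined by $h$ equations, and let $Z=V(\mathfrak a)$ have dimension at most $h-2$. Suppose that $b\in S$ satisfies $Z\cap V(b)=Z\cap X$, and that $(\mathfrak a/\mathfrak a^2)_b$ is generated by $h-1$ elements. Then $X\cup V(\mathfrak a+(f))$ is defined by $h$ equations, for every $f\in S$.*

*Proof.* Write $X=V(q_1,\dots,q_h)$. By Lemma 2.2, after adding multiples of $q_h$ to the other equations, we have
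$$Z\cap V(q_1,\dots,q_{h-1})=Z\cap X.$$
So for large $N$, both $b^N$ and $q_h^N$ lie in $\mathfrak a+(q_1,\dots,q_{h-1})$. Hence there is $s\in S$ with
$$s\equiv q_h^N \pmod{(q_1,\dots,q_{h-1})},\qquad s\equiv b^N\pmod{\mathfrak a}.$$
Then $X=V(s,q_1,\dots,q_{h-1})$, $Z\cap V(s)\subseteq X$, and $(\mathfrak a/\mathfrak a^2)_s=(\mathfrak a/\mathfrak a^2)_b$. Apply Lemma 2.1. ∎

### 5.1. An extension lemma

The *stellar subdivision* at a nonempty face $\sigma$, with new vertex $u$, replaces each face $G\supseteq\sigma$ by the sets $(G\cup\{u\})\setminus\{r\}$, $r\in\sigma$, and their subsets. These sets are exactly the successors of $G$ under the shear $(\sigma,u)$.

A *realization* of a complex $\Sigma$ in a complex $\Gamma$ on $E$ assigns a vector $\pi(u)\in K^E$ to each vertex $u$ of $\Sigma$. We require that the vectors of each face be linearly independent and lie in a common $L_G$ with $G\in\Gamma$.

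The next proof follows the standard topological argument for extending maps into a union of two spaces.

**Lemma 5.2.** *Let $\Gamma$ be pure and shellable, with facets of size $d$. Let $\Sigma$ be a complex whose faces have size at most $d$, and let $\pi$ realize a subcomplex $\Sigma_0$ in $\Gamma$. Then, after a sequence of stellar subdivisions at faces outside $\Sigma_0$, the map $\pi$ extends to a realization of the subdivided complex.*

*Proof.* We use induction on $d$, and then on the number of facets of $\Gamma$. The case $d=0$ is trivial.

First subdivide all faces outside $\Sigma_0$, in order of decreasing size. After this, the vertices of any face $\sigma$ that belong to $\Sigma_0$ form a face $\sigma_0$ of $\Sigma_0$.

If $\Gamma$ is the simplex on $G$, send the remaining vertices to general points of $L_G$.

Otherwise write $\Gamma=\Gamma_1\cup\Gamma_2$, where $\Gamma_2$ is generated by the last facet of a shelling and $\Gamma_1$ by the earlier ones. The intersection $\Gamma_{12}$ is generated by some maximal proper faces of a simplex. So it is pure and shellable, with facets of size $d-1$.

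For each facet $\sigma$ of $\Sigma$, choose one $i\in\{1,2\}$ such that $\pi(\sigma_0)$ lies in some $L_G$ with $G\in\Gamma_i$. Let $\Sigma_i$ be generated by the facets assigned to $i$, and put $\Sigma_{12}=\Sigma_1\cap\Sigma_2$. Then $\pi$ realizes $\Sigma_0\cap\Sigma_i$ in $\Gamma_i$. Hence it realizes $\Sigma_0\cap\Sigma_{12}$ in $\Gamma_{12}$.

A nonempty face of $\Sigma_{12}$ lies in two distinct facets, so it has size at most $d-1$. By induction on $d$, subdivide $\Sigma_{12}$ and extend $\pi$ to a realization of it in $\Gamma_{12}$. Perform the same subdivisions in $\Sigma$, keeping the notation.

By induction on the number of facets, now extend $\pi$ from $(\Sigma_0\cap\Sigma_i)\cup\Sigma_{12}$ to a realization in $\Gamma_i$ of a subdivision of $\Sigma_i$, for $i=1,2$. These subdivisions take place at faces outside $\Sigma_0\cup\Sigma_{12}$. So the two extensions fit together. ∎

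### 5.2. A carrier for a new facet

**Proposition 5.3.** *Let $\Gamma$ be pure and shellable, with facets of size $d\ge1$, and let $n\ge2d+3$. Let $\emptyset\ne\rho\subseteq F\subseteq E$ with $|F|=d$. Suppose that a subset of $F$ belongs to $\Gamma$ exactly when it does not contain $\rho$. Put $X=X_\Gamma$.*

*Then there are an ideal $\mathfrak a$ and elements $b,f\in S$ such that $Z=V(\mathfrak a)$ has dimension $d+1$ and:*

1. *$Z\cap V(b)=Z\cap X$;*
2. *$(\mathfrak a/\mathfrak a^2)_b$ is free of rank $n-d-1$;*
3. *$V(\mathfrak a+(f))\setminus X=L_F\setminus X$.*

*Proof.* **Step 1: a degeneration of $L_F$.** Let $\Sigma_0$ be the complex of subsets of $F$ that do not contain $\rho$. It is realized in $\Gamma$ by $v\mapsto\varepsilon_v$.

Subdivide the simplex on $F$ at $\sigma_1=\rho$, with new vertex $u_1$. By Lemma 5.2, further subdivisions at faces $\sigma_2,\dots,\sigma_k\notin\Sigma_0$, with new vertices $u_2,\dots,u_k$, give a complex $\Sigma$ with a realization $\pi$ in $\Gamma$ extending the given one. Each $\sigma_j$ with $j\ge2$ contains one of $u_1,\dots,u_{j-1}$.

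Put $U=F\cup\{u_1,\dots,u_k\}$. Regard $\pi$ as a linear map $\mathbb A^U\to\mathbb A^E$, with $\pi(\varepsilon_v)=\varepsilon_v$ for all $v\in F$. It maps $X_\Sigma$ into $X$. It is finite on $X_\Sigma\cup L_F$, because it is injective on each of the subspaces in this union.

Apply (2) and Lemma 3.1 to the shears $(\sigma_1,u_1),\dots,(\sigma_k,u_k)$ of $\mathbb A^U$. Composing them in this order, with suitable parameters $t^{N_1},\dots,t^{N_k}$ and $N_j\geq 1$, gives a family $\chi$ with
$$\lim\nolimits_\chi L_F\subseteq X_\Sigma. \tag{3}$$

Put $\tau=t^{-1}$, $p=x_\rho$, and $P=K[\tau,\ x_v:v\in F]$. The restriction of $\chi$ to $L_F$ has coordinates
$$z_v=x_v\quad(v\in F),\qquad z_{u_j}=\tau^{N_j}\prod_{u\in\sigma_j}z_u.$$
Thus $z_{u_1}=\tau^{N_1}p$, and every $z_{u_j}$ is a monomial of $P$ divisible by $\tau p$.

**Step 2: the variety swept out.** Put
$$\ell=\tau p^2,\qquad A=K[\ell,\ z_u:u\in U]\subseteq P,\qquad T=\operatorname{Spec}A.$$
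Then $A_p=P_p$. So $T$ has dimension $d+1$, and its open set $T_p=\{p\ne0\}$ is $(L_F\setminus X)\times\mathbb A^1$. Let $z:T\to\mathbb A^U$ be the map with coordinates $z_u$.

We claim that

$$\text{on } V(p)\subseteq T \text{ we have } \ell=0 \text{ and } z\in X_\Sigma. \tag{4}$$

The first assertion follows from $\ell^{N_1}=z_{u_1}p^{2N_1-1}$. For the second, let $\xi$ be a point of the scheme $V(p)$. Choose a valuation ring $\mathcal O$ of $\operatorname{Frac}A$ dominating the local ring at $\xi$.

- If $\tau\in\mathcal O$, then every $z_{u_j}$ lies in $p\mathcal O$ and so vanishes at $\xi$. Hence $z(\xi)\in L_F\cap V(x_\rho)=X_{\Sigma_0}$.
- If $\tau\notin\mathcal O$, then $t$ lies in the maximal ideal of $\mathcal O$. For $H\in I(\chi,L_F)$, reduce the identity $H(z,t)=0$ modulo that ideal. This gives $H(z(\xi),0)=0$, so $z(\xi)\in X_\Sigma$ by (3).

This proves (4).

Put $\Phi_0=\pi\circ z$. The set $V(\ell)\cap T_p$ is $(L_F\setminus X)\times\{0\}$. All $z_{u_j}$ vanish there, and $\Phi_0$ restricts to the inclusion of $L_F\setminus X$.

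Since $A/(\ell)$ is generated by the $z_u$, the map $z$ embeds $V(\ell)_{\rm red}$ as a closed subscheme of $X_\Sigma\cup L_F$. Therefore $\Phi_0$ is finite on $V(\ell)$.

**Step 3: a map to $\mathbb A^E$.** Regard $A$ as an $S$-algebra through $\Phi_0$. For each of the listed generators $a$ of $A$, choose a monic polynomial $M_a$ over $S$ with $M_a(a)\in\ell A$. Let $w_1,\dots,w_c\in\ell A$ be the list consisting of $\ell$, all $\ell a$, and all $M_a(a)$. Define
$$\Psi=(\Phi_0,w):T\to\mathbb A^E\times\mathbb A^c.$$
Identify $\mathbb A^E$ with $\mathbb A^E\times\{0\}$. The map $\Psi$ has the following properties.

- (i) It equals $\Phi_0$ on $V(\ell)$.
- (ii) It is finite.
- (iii) $\Psi^{-1}(X)=V(p)$.
- (iv) It is injective on the geometric points of $T_p$ and on their tangent spaces.

Property (i) is clear, and (ii) follows from the monic equations. Property (iii) follows from Step 2, since $\ell$ is a coordinate of $\Psi$. For (iv), where $\ell\ne0$ we recover every generator as $a=(\ell a)/\ell$. Along $T_p\cap V(\ell)$, the map $\Phi_0$ embeds $\{\tau=0\}$, and $d\ell=p^2d\tau$ detects the remaining tangent direction. The coordinate $\ell$ separates these two loci.

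If $c\ge1$, project along a general direction onto the hyperplane where the last coordinate is zero. This projection is the identity on $\mathbb A^E$. It preserves (i)–(iv), provided its direction in $\mathbb P^{n+c-1}$ avoids:

- the points at infinity of $\Psi(T)$, a set of dimension at most $d$;
- the secant directions of $\Psi(T_p)$, of dimension at most $2d+2$;
- the tangent directions of $\Psi(T_p)$, of dimension at most $2d+1$;
- the directions from $\Psi(T_p)$ to $X$, of dimension at most $2d+1$.

Since $n+c-1\ge2d+3$ and $K$ is infinite, such a direction exists over $K$. Repeating, we obtain $\Phi:T\to\mathbb A^E$ satisfying (i)–(iv).

**Step 4: conclusion.** Let $\mathfrak a$ be the kernel of $\Phi^*:S\to A$. Put $C=S/\mathfrak a\subseteq A$ and $Z=V(\mathfrak a)=\Phi(T)$.

By (ii)–(iv), the map $T_p\to\mathbb A^E\setminus X$ is a closed immersion. So the finite $C$-module $A/C$ is supported on $Z\cap X$. By (iii), the conductor of $C\subseteq A$ contains some power $p^N$ with $N\ge1$. That is, $p^NA\subseteq C$.

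Choose $b,f\in S$ mapping to $p^N$ and $p^N\ell$. Then assertion 1 follows from (iii), and assertion 3 follows from (i) and (iii).

Finally, $C_b=P_p$ is smooth over $K$, and its module of differentials is free of rank $d+1$. By the conormal sequence, $(\mathfrak a/\mathfrak a^2)_b$ is stably free of rank $n-d-1>d+1$. By Bass's cancellation theorem [Ba], a stably free module whose rank exceeds the dimension of the Noetherian base ring is free. This proves assertion 2. ∎

### 5.3. Proof of Theorem B

Put $d=d(\Delta)$, $m=\dim\Delta+1$ and $h=n-d$. The hypothesis says $n\ge2m+3$, so $h-2\ge m+1$. We may assume $d\ge1$. By (1), it suffices to define $X_\Delta$ by $h$ equations.

Suppose first that $\Delta$ is pure. We use induction along a shelling, with the ground set fixed. The first facet gives a linear space of codimension $h$. At a later step we add a facet $F$ to a shellable complex $\Gamma$. The shelling condition provides a face $\rho$ as in Proposition 5.3. The resulting $Z$ has dimension $d+1\le h-2$. So Proposition 5.1 shows that $X_\Gamma\cup L_F$ is defined by $h$ equations.

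In general, the faces of size at most $d$ form a pure shellable complex [BW, Theorem 2.9]. By the pure case, its zero set is defined by $h$ equations. Add the remaining faces $G$ in order of increasing size. At each step apply Proposition 5.1 with $Z=L_G$, $b=x_G$ and $f=0$. This is permitted because $|G|\le m\le h-2$, and because the ideal of $L_G$ has $n-|G|\le h-1$ generators. ∎

## 6. An obstruction from the fundamental group

We use Grothendieck's purity theorem [SGA2, Exposé X, Théorème 3.4]. It states that if $B$ is a Noetherian local complete intersection of dimension at least 3, then every finite étale cover of its punctured spectrum extends to a finite étale cover of $\operatorname{Spec}B$.

**Proposition 6.1.** *Let $\Delta$ be pure and connected, with facets of size $d\ge3$. If $\pi_1(\Delta)$ has a proper subgroup of finite index, then $I_\Delta$ is not a set-theoretic complete intersection over any field.*

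*Proof.* We may assume that $K$ is algebraically closed. Let $\tilde\Delta\to\Delta$ be a connected simplicial covering of finite degree $k\ge2$. Sending $\varepsilon_{\tilde v}$ to $\varepsilon_v$, for each lift $\tilde v$ of $v$, defines a finite map $X_{\tilde\Delta}\to X_\Delta$. The origin is the only point over the origin.

The preimage of the open set $\{x_v\ne0\}$ is the disjoint union of the $k$ open sets $\{x_{\tilde v}\ne0\}$. Each maps isomorphically, because a covering identifies the star of $\tilde v$ with the star of $v$. So the map is étale of degree $k$ away from the origin.

Complete at the origin. We obtain a degree $k$ étale cover of the punctured spectrum of $K[[x]]/I_\Delta K[[x]]$. This cover is connected, because $\tilde\Delta$ is connected.

Suppose that $I_\Delta=\sqrt{(f_1,\dots,f_{n-d})}$. Then $B=K[[x]]/(f_1,\dots,f_{n-d})$ is a complete intersection of dimension $d\ge3$, with reduction $K[[x]]/I_\Delta K[[x]]$. Étale covers are insensitive to nilpotents, so our cover lifts to the punctured spectrum of $B$. By purity it extends to $\operatorname{Spec}B$. Since $B$ is complete with algebraically closed residue field, the cover is trivial. This contradicts its connectedness. ∎

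**Proof of Theorem C.** The Poincaré sphere is a closed 3-manifold with the integral homology of $S^3$. Its triangulations are therefore Gorenstein over every field, and their 2-skeleta are Cohen–Macaulay over every field [BH, Chapter 5]. In both cases the fundamental group has order 120. Apply Proposition 6.1. ∎

Nagel and Römer show that homology spheres are *weakly* vertex decomposable [NR, proofs of Corollaries 3.6 and 3.7]. So Theorem A does not extend to their larger class: it is not enough for the deletion to be Cohen–Macaulay.

I do not know whether the bound on $n$ in Theorem B can be removed, or whether the equations in Theorems A and B can always be chosen homogeneous.
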